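\documentclass[10pt]{amsart}
\usepackage{amsthm,amssymb,amsmath}

\newtheorem{thmA}{Theorem}
\renewcommand{\thethmA}{\Alph{thmA}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{notation}[theorem]{Notation}

\newcommand{\Irr}{\operatorname{Irr}}
\newcommand{\bl}{\operatorname{bl}}
\newcommand{\Br}{\operatorname{Br}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\NN}{\operatorname{N}}
\newcommand{\Cent}{\operatorname{C}}
\newcommand{\Z}{\operatorname{Z}}
\newcommand{\w}{\widetilde}
\newcommand{\wh}{\widehat}
\newcommand{\bG}{\mathbf G}
\newcommand{\bH}{\mathbf H}
\newcommand{\bL}{\mathbf L}
\newcommand{\bU}{\mathbf U}
\newcommand{\bT}{\mathbf T}
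\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\renewcommand{\labelenumi}{(\alph{enumi})}

\title[Clifford theory and the Alperin--McKay conjecture]{Clifford theory of height zero characters and the Alperin--McKay conjecture for the prime 3}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We verify the inductive Alperin--McKay condition for all finite simple groups at the prime $3$. Hence the Alperin--McKay conjecture holds for the $3$-blocks of all finite groups, and it holds by means of bijections that give block isomorphic character triples. The Clifford theory of a group of Lie type is compared with that of a local subgroup at an auxiliary large prime, where the recently announced numerical Alperin weight conjecture provides the necessary equalities. A congruence for Lusztig induction then carries the result to the prime $3$.
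\end{abstract}

\maketitle

{\small\tableofcontents}

\section{Introduction}

The Alperin--McKay conjecture asserts that a $p$-block of a finite group and its Brauer correspondent have equally many characters of height zero. Sp\"ath \cite{Sp13} reduced it to the inductive Alperin--McKay condition (inductive AM condition) on simple groups. This condition asks for a bijection under which corresponding characters have the same Clifford theory, compatibly with block induction. Navarro and Sp\"ath \cite{NS} conjectured that such bijections exist in every finite group. Koshitani and Sp\"ath \cite{KS} gave evidence for this by showing that blocks control the Clifford theory over Dade's ramification group \cite{Dade}.

Ruhstorfer \cite{Ru25} has proved the conjecture for $p=2$, and Cabanes and Sp\"ath \cite{CS25} have proved its block-free version, the McKay conjecture, for all primes. For $p\geq5$ the inductive AM condition is known for several series of classical groups, see \cite{BS,Ru22b,BR}. The prime $3$ is excluded there. It is bad for all exceptional groups, it divides the orders of centres and of graph automorphisms, and the toral part of a defect group need not be characteristic. We settle this prime.

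\begin{thmA}\label{thmA}
Let $B$ be a $3$-block of a finite group $G$ with defect group $D$, and let $B'$ be its Brauer correspondent in $\NN_G(D)$. Then $B$ and $B'$ have the same number of irreducible characters of height zero.
\end{thmA}

We also obtain the conjecture of Navarro and Sp\"ath for this prime. We write $\Irr_0(b)$ for the set of height zero characters of a block $b$.

\begin{thmA}\label{thmB}
Let $N\lhd G$ be finite groups, $b$ a $3$-block of $N$ with defect group $D$, and $b'$ its Brauer correspondent in $\NN_N(D)$. There is an $\NN_G(D)_b$-equivariant bijection $\chi\mapsto\chi'$ from $\Irr_0(b)$ onto $\Irr_0(b')$ such that the character triples $(G_\chi,N,\chi)$ and $(\NN_G(D)_{\chi'},\NN_N(D),\chi')$ are block isomorphic.
\end{thmA}

Both are consequences of the following statement.

\begin{thmA}\label{thmC}
Every finite non-abelian simple group satisfies the inductive AM condition for the prime $3$.
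\end{thmA}

The proof uses the classification of finite simple groups, the block theory of groups of Lie type, and Breuer's computations \cite{Breuer} for sporadic groups and exceptional covers. It also uses one result that is so far available only as a preprint, the numerical blockwise Alperin weight conjecture \cite{OAI}. That result enters only in Lemma~\ref{count}, for blocks with abelian defect groups. We make no claim about primes $p\geq5$.

By \cite{Ru22a}, the main task is to treat strictly quasi-isolated blocks of groups of Lie type over $\mathbb F_q$ with $3\nmid q$. The usual approach computes the Clifford theory of normalizers of Levi subgroups type by type. We replace $q$ by $q^n$ for a large prime $n$, which by the Glauberman--Watanabe correspondence does not change the problem. There is then a large prime $\ell$ modulo which $q^n$ has the same order $d\in\{1,2\}$ as modulo $3$, and the $\ell$-blocks have abelian defect groups. For $d=1$ the Clifford theories are matched by a graded form of an argument of Puig \cite{Puig}. For $d=2$ we show that the local side has the largest possible number of characters, so that an equality of numbers forces an equality of cocycles. The prime $3$ is special in two ways: the relative Weyl groups are real, and for $d=2$ the field automorphisms have odd order.

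Coprime field automorphisms were studied in this way by Hartley and Turull \cite{HT} and by Geck \cite{Geck}. The passage through a regular embedding follows the pattern of \cite{CS13,BS}. Lemma~\ref{cong} is a numerical form of the Brauer construction on Deligne--Lusztig varieties \cite{Rickard,BDR}; it replaces Malle's determination \cite{Ma07} of the series that contain characters of $p'$-degree.

Section~\ref{sec2} contains the notation and general lemmas. In Section~\ref{sec3} we enlarge the field and describe the relevant $3$-blocks. Section~\ref{sec4} matches the Clifford theories at $\ell$. In Section~\ref{sec5} we return to the prime $3$ and prove the three theorems.

\section{Notation and general lemmas}\label{sec2}

\begin{notation}[Characters and blocks]
We follow \cite{Isa,Nav}. In this section $p$ is any prime, $(\mathcal K,\cO,k)$ is a large enough $p$-modular system, and $^*\colon\cO\to k$ is the reduction map. We write $\bl(\chi)$ for the block of $\chi$, $[\ ,\ ]$ for the inner product of characters, and $\Br_Q$ for truncation to the centralizer of $Q$. Blocks are identified with their idempotents. Stabilizers are indicated by subscripts.
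\end{notation}

\begin{notation}[Block isomorphisms]\label{not_iso}
Let $G\lhd A$, let $Q$ be a $p$-subgroup of $G$, and put $H:=\NN_A(Q)$ and $M:=\NN_G(Q)$. Let $\chi\in\Irr(G)$ and $\chi'\in\Irr(M)$ with $A_\chi=GH_{\chi'}$. A \emph{matching} of $\chi$ and $\chi'$ is a pair of associated projective representations $\cP$ of $A_\chi$ and $\cP'$ of $H_{\chi'}$ that have the same factor set on $A_\chi/G\cong H_{\chi'}/M$, with roots of unity as values, and that assign the same scalar to each element of $\Cent_{A_\chi}(G)$. Tensoring with projective representations of $J/G$ gives bijections
\[\Irr(J\mid\chi)\longrightarrow\Irr(J\cap H\mid\chi'),\quad\psi\longmapsto\psi'\qquad(G\leq J\leq A_\chi).\]
The matching is a \emph{block isomorphism} if always $\bl(\psi')^J=\bl(\psi)$.

Let $x\in A_\chi$, and let $y\in\cO[Gx]$ commute with $G$. Then $\cP(y)$ and $\cP'(\Br_Q(y))$ are scalars. We denote their images in $k$ by $s(y)$ and $s'(y)$. Every class sum of $J$ is a sum of such elements $y$, and the central character of $\bl(\psi')$ vanishes on class sums outside $\Cent_A(Q)$. So the matching is a block isomorphism if $s=s'$. Conversely, suppose that $J$ is generated by $G$, $x$ and central elements, and that $\bl(\psi')^J=\bl(\psi)$ for one extension $\psi$ of $\chi$. Then $s=s'$ on the coset $Gx$, because the elements $y$ are central in $\cO J$.

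Let $G$ be quasi-simple and let $A$ induce all its automorphisms. A block $b$ of $G$ with non-central defect group $D$ satisfies the inductive AM condition if the following holds for some non-central characteristic subgroup $Q$ of $D$: there is an $H_b$-equivariant bijection from $\Irr_0(b)$ onto the height zero characters of the Brauer correspondent of $b$ in $M$, and corresponding characters admit a block isomorphism. The choice of $A$ is irrelevant; see \cite{Sp18}. Blocks of central defect impose no condition.
\end{notation}

The next lemma is in the spirit of \cite[Theorem C]{KS}. The group $K$ in it is the ramification group of $\bl(\chi)$ in $A_\chi$.

\begin{lem}\label{correct}
Consider a matching with $\bl(\chi')^G=\bl(\chi)$. The elements $x\in A_\chi$ such that $s$ is non-zero on the coset $Gx$ form a subgroup $K\leq G\Cent_A(Q)$. There is a homomorphism $\kappa\colon K/G\to k^\times$, trivial on $\Cent_{A_\chi}(G)$, such that $s'=\kappa(x)s$ on $Gx$ for $x\in K$, and $s=s'=0$ outside $K$. If $\kappa$ extends to $A_\chi/G$, then $\chi$ and $\chi'$ admit a block isomorphism.
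\end{lem}

\begin{proof}
The maps $s$ and $s'$ are multiplicative up to the same factor set, and they agree on $\Z(\cO G)$. Let $y$ and $y_1$ be supported on a coset $Gx$ of order $m$. Then $y^m$ and $y_1y^{m-1}$ lie in $\Z(\cO G)$. Hence
\[s(y)^m=s'(y)^m\quad\text{and}\quad s(y_1)s(y)^{m-1}=s'(y_1)s'(y)^{m-1}.\]
So $s(y)$ and $s'(y)$ vanish together, and their ratio depends only on $Gx$ and is multiplicative. If $s'(y)\neq0$, then $Gx$ meets $\Cent_A(Q)$. For the last statement, multiply $\cP'$ by the inverse of a lift of an extension of $\kappa$.
\end{proof}

By \cite{OAI}, the number of irreducible Brauer characters in any block of any finite group equals the number of conjugacy classes of its weights. By \cite{KR} it follows that a block with abelian defect groups has as many ordinary irreducible characters as its Brauer correspondent.

\begin{lem}\label{count}
Let $\sigma$ be an automorphism of prime order $n\neq p$ of a finite group $\Gamma$. Let $B$ be a $\sigma$-stable block with a $\sigma$-stable abelian defect group $Q$, and let $B'$ be its Brauer correspondent. Then $\sigma$ fixes equally many characters in $\Irr(B)$ and in $\Irr(B')$.
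\end{lem}

\begin{proof}
If $\sigma$ fixes $u$ characters of $B$, then $\Gamma\rtimes\langle\sigma\rangle$ has $nu+(|\Irr(B)|-u)/n$ irreducible characters above $B$. The same formula holds for $B'$. The blocks covering $B$ have defect group $Q$, and by the Harris--Kn\"orr theorem their Brauer correspondents are the blocks covering $B'$. Apply the statement above to these blocks and to $B$.
\end{proof}

Let $\sigma$ be an automorphism of prime order $n\nmid|G|$, $n\neq p$, that centralizes a Sylow $p$-subgroup of $G$. Then it centralizes every $\sigma$-stable $p$-subgroup. By Watanabe's theorem \cite{Wat}, all characters in a $\sigma$-stable block $b$ are $\sigma$-invariant, and the Glauberman correspondence $\chi\mapsto\chi_0$ maps them, preserving heights, onto a block $b_0$ of $G_0:=\Cent_G(\sigma)$. The blocks $b$ and $b_0$ have a common defect group, and the same correspondence on centralizers identifies their Brauer categories. Every block of $G_0$ arises in this way.

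\begin{lem}\label{descent}
In this situation let $G\lhd A$ with $n\nmid|A|$. Let $\sigma$ act on $A$, trivially on $A/G$, and assume that $A_0:=\Cent_A(\sigma)$ satisfies $\Cent_{A_0}(G_0)\leq\Cent_A(G)$. Let $Q$ be normal in a $\sigma$-stable defect group $D$ of $b$. Let $c$ be a $\sigma$-stable block of $\NN_G(Q)$ with defect group $D$ and $c^G=b$. If there is an $\NN_A(Q)_b$-equivariant bijection $\Irr_0(b)\to\Irr_0(c)$ with block isomorphisms, then there is such a bijection for $b_0$, $c_0$ and $A_0$.
\end{lem}

\begin{proof}
The Glauberman correspondences are $A_0$-equivariant and so transport the bijection. Take a block isomorphism for $\chi$ and $\chi'$. In the central extension of $A_\chi$ defined by the factor set, which may be taken of order prime to $n$, the matching consists of extensions $\wh\chi$ and $\wh\chi'$. These are $\sigma$-invariant.

The Glauberman correspondent of a character is, up to sign, the function $g\mapsto\theta(g\sigma)$, where $\theta$ is its canonical extension \cite[(13.6), (13.14)]{Isa}. Hence $\wh\chi_0$ extends $\chi_0$, it has the same scalars as $\wh\chi$, and $(\wh\chi\eta)_0=\wh\chi_0\eta$ for irreducible characters $\eta$ trivial on $G$. The same holds for $\wh\chi'$ and over every intermediate group. So we get a matching of $\chi_0$ and $\chi_0'$ whose bijections are $\psi_0\mapsto(\psi')_0$.

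The relation $\bl(\psi')^J=\bl(\psi)$ says that $\psi'$ lies over a block $e$ of $\Cent_J(Q)$ such that $(Q,e)$ is a $\bl(\psi)$-Brauer pair. It is preserved by Watanabe's theorem for $J$ and by \cite[(13.29)]{Isa}.
\end{proof}

The last lemma of this section will be used for two different primes.

\begin{lem}\label{cong}
Let $\bH$ be a connected reductive group in characteristic different from $p$, with Frobenius map $F$ and $F$-stable Levi subgroup $\bL$. Put $H:=\bH^F$ and $L:=\bL^F$. Let $Q\leq\Z(\bL)^F$ be a $p$-group with $\Cent^\circ_{\bH}(Q)=\bL$ and $\Cent_H(Q)=L$. Let $e$ be a block of $L$ with defect group $Q$, and let $m$ be the common degree of its characters. For $\chi\in\Irr(H)$ put
\[S(\chi):=\sum_{\mu\in\Irr(e)}[\chi,R_L^H\mu].\]
\begin{enumerate}
\item If $(Q,e)$ is not a $\bl(\chi)$-Brauer pair, then $p\mid S(\chi)$.
\item If $(Q,e)$ is normal in a maximal $\bl(\chi)$-Brauer pair $(D,e_D)$, then
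\[S(\chi)\equiv t\,\frac{\chi(1)}{|H:\NN_H(Q,e)|\,m}\pmod p,\]
where $p\nmid t$, and $t=1$ if $D=Q$. In this case $p\nmid S(\chi)$ if and only if $\chi$ has height zero.
\end{enumerate}
\end{lem}

\begin{proof}
Call an $\cO Le$-lattice \emph{negligible} if none of its summands has vertex $Q$. Its rank is then divisible by $p|L:Q|_p=pm_p$. So the number of its irreducible constituents, counted with multiplicity, is divisible by $p$.

Let $\mathbf Y=\{g\bU\mid g^{-1}F(g)\in\bU F(\bU)\}$ be the variety that defines $R_L^H$. It contains the $H\times L$-set $H\bU/\bU\cong H$. Stabilizers of points project injectively into $L$. Suppose that the projection of the stabilizer of $g\bU$ contains $Q$. By the Schur--Zassenhaus theorem in $Q\bU$ we may choose $g$ with $gQg^{-1}\leq H$. Then $g^{-1}F(g)$ centralizes $Q$. As $\Cent_{\bU}(Q)=\Cent_{F(\bU)}(Q)=1$, coprime action shows that $1$ is the only $Q$-fixed point of $\bU F(\bU)$. So $g\in H$.

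By \cite[Theorem 3.2]{Rickard}, the Lefschetz character of $\mathbf Y\setminus H$ is an integral combination of characters of summands of permutation lattices on cosets of point stabilizers. Hence the $e$-part of ${}^*R_L^H\chi-\chi_L$ is an integral combination of characters of negligible lattices. This gives $S(\chi)\equiv\chi(e)/m\pmod p$. Part (a) now follows from Nagao's theorem.

For (b) let $z\in\Z(\cO H)$ be the sum of the conjugates of $e$, taken over the conjugates of $(Q,e)$. Then $\omega_\chi(z)=|H:\NN_H(Q,e)|\chi(e)/\chi(1)$. Applying $\Br_D$ we see that $\omega_\chi(z)$ is congruent to the number $t$ of conjugates of $(Q,e)$ that are normal in $(D,e_D)$. By Burnside's fusion argument these form one orbit of $\NN_H(D,e_D)$. The stabilizer of $(Q,e)$ contains $D\Cent_H(D)$, so $p\nmid t$. Finally $D/Q$ is a Sylow $p$-subgroup of $\NN_H(Q,e)/L$. So the valuation of the displayed fraction is the height of $\chi$.
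\end{proof}

\section{Quasi-isolated 3-blocks over a large field}\label{sec3}

From now on $p=3$, and blocks are $3$-blocks unless we say otherwise.

\begin{notation}[Enlarging the field]\label{not_field}
Let $\bG$ be a simple simply connected group in characteristic $r\neq3$. Let $F_0$ be a Frobenius map for an $\mathbb F_{q_0}$-structure such that $G_0:=\bG^{F_0}$ is quasi-simple. Let $d\in\{1,2\}$ be the order of $q_0$ modulo $3$. Fix a regular embedding $\bG\leq\w\bG$ to which the field and graph automorphisms extend.

Choose a sufficiently large prime $n$ that is congruent to $1$ modulo a sufficiently divisible integer. We call a quantity \emph{small} if it is bounded in terms of $(\w\bG,F_0)$ alone, and we take $n$ larger than twice each small quantity that occurs. Put
\[F:=F_0^n,\qquad q:=q_0^n,\qquad G:=\bG^F,\qquad \w G:=G\,\w\bG^{F_0}.\]
Then $\w\bG^F$ is the direct product of $\w G$ and a central $3'$-group, so we may apply the theory of groups with connected centre to $\w G$. The map $F_0$ induces an automorphism $\sigma$ of order $n$. It fixes every point of every small set on which it acts.

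Let $E$ be the Hall $n'$-subgroup of the group of field and graph automorphisms of $\w G$, and let $A:=\w G\rtimes E$. The group $E$ is abelian, or it is the product of $\mathfrak S_3$ and a cyclic group. Since $q\equiv q_0\pmod n$ we have $n\nmid|A|$, and moreover $3\nmid|G:G_0|$. The group $A_0:=\Cent_A(\sigma)$ induces all automorphisms of $G_0$, and $\Cent_A(G)=\Z(\w G)=\Cent_{A_0}(G_0)$. So the hypotheses on the groups in Lemma~\ref{descent} hold.

Let $\ell$ be a primitive prime divisor of $q_0^{dn}-1$. Then $\ell>n$, so $\ell$ divides no small positive integer, in particular not $|A_0|$. The order of $q$ modulo $\ell$ is $d$, as it is modulo $3$. The Mackey formula holds for $\bG$, since $q>2$ \cite{BM}.
\end{notation}

A block in $\cE_3(G,s)$, with $s$ a semisimple $3'$-element of the dual group, is \emph{strictly quasi-isolated} if $\Cent^\circ_{\bG^*}(s)\Cent_{\bG^*}(s)^F$ lies in no proper Levi subgroup.

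\begin{lem}\label{series}
Let $b$ be a $\sigma$-stable block of $G$. If $b_0$ is strictly quasi-isolated, then so is $b$.
\end{lem}

\begin{proof}
Let $\chi\in\Irr(b)\cap\cE(G,s)$ with $s$ a $3'$-element. By coprime action we may assume that $F_0$ fixes $s$, and that $\chi$ is a constituent of $R_{\bT}^G(\theta)$ for a $\sigma$-stable pair $(\bT,\theta)$ belonging to $s$. Let $\theta_0$ be the restriction of $\theta$ to $\bT^{F_0}$. Since $n\equiv1\pmod{|G_0|}$, the character $\theta_0$ also belongs to $s$.

On $G_0$ we have $R_{\bT}^G(\theta)\equiv R_{\bT}^{G_0}(\theta_0)\pmod n$, by the character formula and the congruence for Green functions \cite{HT,Geck}. Each constituent of $R_{\bT}^G(\theta)$ is $\sigma$-invariant, and is congruent up to sign to its Glauberman correspondent. As the multiplicities are small, $\chi_0\in\cE(G_0,s)$. Finally $F$ and $F_0$ act alike on the component group of $\Cent_{\bG^*}(s)$.
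\end{proof}

We collect the known structure of these blocks.

\begin{prop}\label{structure}
Let $b$ be a strictly quasi-isolated block in $\cE_3(G,s)$ with non-central defect groups. There is a $d$-cuspidal pair $(\bL,\lambda)$ with $\lambda\in\cE(L,s)$ such that the following hold for $T:=\Z(\bL)^F_3$ and $f:=\bl(\lambda)$.
\begin{enumerate}
\item $\Cent^\circ_{\bG}(T)=\bL$, $\Cent_G(T)=L$, and $f$ has defect group $T$.
\item $(T,f)$ is normal in a maximal $b$-Brauer pair $(D,e)$.
\item Every automorphism that stabilizes $b$ stabilizes the $G$-class of $(\bL,\lambda)$.
\item $\NN_G(\bL,\lambda)/L$ has a normal subgroup $W^\circ$ of index prime to $3$ that is the relative Weyl group of the corresponding unipotent pair of $\Cent^\circ_{\bG^*}(s)$.
\end{enumerate}
\end{prop}

\begin{proof}
Part (c) is \cite[Theorem A]{KM15}. For the exceptional types and ${}^3D_4$ the other parts are in \cite{En00} if $s=1$, and in \cite[Theorem 1.2 and Sections 3--6]{KM13} otherwise.

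In the classical types $3$ is good, and we use \cite[Section 4]{CE99}. Here $F$ permutes the components of $\Cent^\circ_{\bG^*}(s)$ in orbits of length prime to $3$, and no factor $\Phi_{3^id}$ with $i>0$ occurs in the centres of its $d$-split Levi subgroups. So $\lambda$ has central defect. If $3\nmid|\Z(G)|$, then the centralizer of $T$ is given by \cite[13.19]{CE04}. Otherwise $G$ is a special linear or unitary group, and $\bL$ consists of block diagonal matrices with at least two blocks, all of the same size prime to $3$. In that case the centralizer of $T$ is read off from the matrices.

Some of these sources use Jordan cuspidality. This is the same as $d$-cuspidality here, by \cite[Theorem 4.2]{CE99} for the prime $\ell$.
\end{proof}

\begin{lem}\label{char}
In Proposition~\ref{structure}, assume that $b$ is not the principal block of $G_2(q)$ and that $T$ is not characteristic in $D$. Then $D$ is extraspecial of order $27$ and exponent $3$, $\Z(D)=\Z(G)_3$, and some $3$-element $\delta\in\w G\cap\Z(\w\bL)$ normalizes $D$ and acts non-trivially on $D/\Z(D)$.
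\end{lem}

\begin{proof}
Let $T_1\neq T$ be an image of $T$ under an automorphism of $D$. The group $B:=T_1T/T\leq W^\circ$ is non-trivial and acts faithfully on $T$. It satisfies
\begin{equation}\label{offend}
[T,B,B]=1\quad\text{and}\quad|T:\Cent_T(B)|\leq|T:T\cap T_1|=|B|.
\end{equation}
Let $\Lambda$ be the $3$-adic cocharacter lattice of $\Z^\circ(\bL)_{\Phi_d}$. Then $T\supseteq\Lambda/3^v\Lambda$, where $3^v=\Phi_d(q)_3$. Let $w\in B$ have order $3$. On the kernel of $1+w+w^2$ in $\Lambda$ we have $(w-1)^2=-3w$, so $v=1$. Hence $B$ has exponent $3$. Call $w$ \emph{cubic} on a lattice if $1+w+w^2$ does not map the lattice into $3$ times itself. Equivalently, the lattice has a free $\mathbb Z_3\langle w\rangle$-summand. By \eqref{offend}, no $w\in B$ is cubic on $\Lambda$ or on a pure sublattice.

{\sf Classical types.} If $3\nmid|\Z(G)|$, then $W^\circ$ acts on $\Lambda$ by signed permutations, and every element of order $3$ is cubic. Otherwise $W^\circ$ permutes the $j$ blocks of $\bL$, and $\Lambda$ is the sum-zero sublattice of $\mathbb Z_3^j$. If $j>3$ and $w$ contains the cycle $(123)$, then the vector $e_1-e_4$ shows that $w$ is cubic. So $j=3$.

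{\sf Exceptional types.} Let $W_1$ be an irreducible component of $W^\circ$ of rank at least $3$ on which $B$ acts non-trivially. By the list of quasi-isolated $3'$-elements \cite{Bon}, it is not of type $A_8$. So the pure sublattice of $\Lambda$ spanned by its roots is homothetic to its $3$-adic root lattice or to the dual of that.

The root lattice is spanned by an irreducible simply laced system, formed by the roots of one length, which we scale to have norm $2$. Suppose that $w$ has both fixed and moved vectors in it. By irreducibility there is a root $\alpha\neq w\alpha$ with $\alpha+w\alpha+w^2\alpha\neq0$. This sum has norm $6$ or $12$, so it is not divisible by $3$. Thus $w$ is cubic on the root lattice and on its dual, which is impossible.

Hence the image of $B$ in $W_1$ acts without fixed vectors. So it has order $3$, and $W_1$ is of type $F_4$, $E_6$ or $E_8$. In these cases the other components of $W^\circ$ have order prime to $3$. Then $|B|=3$ and $|T:\Cent_T(B)|\geq9$, contrary to \eqref{offend}.

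It remains to consider components of type $A_2$ or $G_2$. No centralizer of a quasi-isolated $3'$-element has a factor $A_2$ here. So by \cite{En00,KM13} such components occur only for the principal blocks of $G_2(q)$ and ${}^3D_4(q)$, and when $\bL$ has type $D_4$ and $\Cent^\circ_{\bG^*}(s)$ has type $E_6$. For ${}^3D_4(q)$ we have $|D:T|=|\Z(D)|=3$ and $|T|\geq27$, contrary to \eqref{offend}. In the last case $\bG$ has type $E_6$ or $E_7$. In type $E_7$ the group $\NN_G(\bL)/L$ has type $B_3$ and acts on $\Lambda$ by signed permutations, so $w$ is cubic.

We are left with $j=3$ in type $A$, and with $\bL$ of type $D_4$ in type $E_6$. In both cases $T=\Lambda/3\Lambda\cong C_3^2$ contains $\Z(G)_3\neq1$, and $|D:T|=3$. This gives the structure of $D$. The Sylow $3$-subgroup $\w T$ of $\Z(\w\bL)^F$ satisfies $[\w T,D]\leq T$. Its image in the adjoint group is the reduction modulo $3$ of a lattice on which $w$ is faithful. By Minkowski's lemma $[\w T,D]\not\leq\Z(D)$, and we take $\delta\in\w T$.
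\end{proof}

\section{Clifford theory at the prime $\ell$}\label{sec4}

\begin{notation}\label{not_XY}
Let $\bL$ be an $F_0$-stable $d$-split Levi subgroup, and let $\mu\in\Irr(L)$ be $d$-cuspidal and $\sigma$-invariant. Put $Q:=\Z(\bL)^F_\ell$. Then $\Cent_{\bG}(Q)=\bL$ by \cite[13.19]{CE04}. For $G\leq J\leq A$ put $N_J:=\NN_J(\bL)=\NN_J(Q)$, and write $N:=N_G$.

Call $J$ \emph{admissible} if $J=G$ or $G\Z(\w G)\leq J\leq\w G$. Up to a central direct factor, $J$ is then a central quotient of a finite reductive group. Indeed, for $J\neq G$ one takes $(\bG\times\Z(\w\bG))/Z_1$ with a suitable $Z_1\leq\Z(\bG)$. So Lusztig series, the Mackey formula and Lemma~\ref{cong} apply to $J$ and $L_J:=J\cap\w\bL$. We write $R$ for Lusztig induction from $L_J$ to $J$, and $\w L$ for $L_{\w G}$.

A $\sigma$-stable semisimple class contains a $\sigma$-fixed element. Hence $\sigma$-invariant characters lie in series labelled by $\ell'$-elements. Let $\mu_J\in\Irr(L_J\mid\mu)$. It is $d$-cuspidal and $\sigma$-invariant, so it is the canonical character of an $\ell$-block with central defect group $Q$ \cite{CE99}. Since $\ell\nmid|N_J:L_J|$, the induced $\ell$-block $\beta(\mu_J)$ of $J$ has defect group $Q$. It determines $\mu_J$ up to $N_J$-conjugacy. Let $X(\mu_J)$ be the set of $\sigma$-invariant characters in $\beta(\mu_J)$, and let $Y(\mu_J):=\Irr(N_J\mid\mu_J)$. As $\Cent_Q(\sigma)=1$, the set $Y(\mu_J)$ consists of the $\sigma$-invariant characters in the Brauer correspondent of $\beta(\mu_J)$.
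\end{notation}

\begin{lem}\label{mult}
The set $X(\mu_J)$ consists of the irreducible constituents of $R\mu_J$. For $\chi\in X(\mu_J)$ the integer $[\chi,R\mu_J]$ is small, and
\[[\chi,R\mu_J]\equiv\frac{\chi(1)}{|J:(N_J)_{\mu_J}|\,\mu_J(1)}\pmod\ell.\]
\end{lem}

\begin{proof}
By the Mackey formula $R\mu_J$ has small norm. So its constituents are $\sigma$-invariant. The other characters in the $\ell$-block of $\mu_J$ lie in series labelled by $\ell$-singular elements. Hence $S(\chi)=[\chi,R\mu_J]$ in Lemma~\ref{cong}, for the prime $\ell$ and every $\sigma$-invariant $\chi$. All characters in $\beta(\mu_J)$ have height zero \cite{KM13}, so that lemma gives the result.
\end{proof}

\begin{theorem}\label{large}
There is an $(N_A)_\mu$-equivariant bijection $X(\mu)\to Y(\mu)$, $\chi\mapsto\chi'$, together with matchings of $\chi$ and $\chi'$, such that the following hold.
\begin{enumerate}
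\item $[\chi,R\mu]=\pm[\chi'_L,\mu]$.
\item If $J\leq A_\chi$ is admissible and $\psi\in\Irr(J\mid\chi)\cap X(\mu_J)$, then $\psi'\in Y(\mu_J)$.
\end{enumerate}
\end{theorem}

Let $\wh A:=G(N_A)_\mu$ be the stabilizer of $X(\mu)$. To obtain the bijection and the matchings it suffices to find a module $V$ for $(G\times N)\Delta N_{\wh A}$ whose restriction to $G\times N$ affords $\sum_\chi\chi\otimes\overline{\chi'}$, and on which $\Delta\Z(\w G)$ acts trivially. Here $\Delta$ denotes the diagonal embedding. Such a module defines an $\wh A/G$-graded Morita equivalence \cite[Section 5.1]{Marcus}. The condition on $\Z(\w G)$ follows from (b) for $J=G\Z(\w G)$.

\begin{proof}[\bf Proof of Theorem~\ref{large} for $d=1$]
In this proof $\cO$ has residue characteristic $\ell$. Let $P=LU$ be a parabolic subgroup of $G$, and let $V_\mu$ be the projective $\cO[L/Q]$-lattice affording $\mu$. Put
\[M:=\Ind_P^{\wh A}V_\mu\quad\text{and}\quad M':=\Ind_L^{N_{\wh A}}V_\mu.\]
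These are $\ell$-permutation modules. Every conjugate of $Q$ in $P$ that contains a vertex of $V_\mu$ is $P$-conjugate to $Q$, and $\NN_P(Q)=L$. So the Brauer construction gives $M(Q)\cong k\otimes M'$.

The algebras $\cH:=\End_{\wh A}(M)$ and $\cH':=\End_{N_{\wh A}}(M')$ are graded by $\wh A/G$. The Brauer construction gives a graded homomorphism $k\otimes\cH\to k\otimes\cH'$. It is surjective, because $M(Q)$ is projective over $N_{\wh A}/Q$. By the Mackey formula and cuspidality, both algebras have dimension $|(N_A)_\mu:L|$. So the map is bijective.

Now $\cH'$ is a twisted group algebra of the $\ell'$-group $(N_A)_\mu/L$, and so it is separable. Hence the isomorphism lifts to a graded isomorphism $\cH\cong\cH'$; the obstructions lie in the degree-preserving summands of Hochschild cohomology groups, which vanish. By Clifford theory
\[V:=\mathcal K\otimes\Big(\Ind_P^GV_\mu\otimes_{\cH_1}(\Ind_L^NV_\mu)^\vee\Big)\]
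is the required module. Over each $J$ the resulting bijection sends a summand of $\Ind_P^JV_\mu$ to its Green correspondent in $\Ind_L^{N_J}V_\mu$. Green correspondents occur with equal multiplicities and lie in Brauer corresponding blocks. This gives (a) and (b).
\end{proof}

For the rest of the section let $d=2$. Then $q$ is an odd power of $r$. Let $\Lambda$ be the cocharacter lattice of $\Z^\circ(\bL)_{\Phi_2}$.

\begin{prop}\label{jordan}
Let $\w\mu\in\Irr(\w L\mid\mu)$ and $W:=(N_{\w G})_{\w\mu}/\w L$. Then $W$ is a reflection group on $\Lambda\otimes\mathbb R$. There is a bijection $\eta\mapsto\chi_\eta$ from $\Irr(W)$ onto $X(\w\mu)$ with $[\chi_\eta,R\w\mu]=\pm\eta(1)$. It is equivariant for the stabilizer of $\w\mu$ in $\Irr(\w G/G)\rtimes N_A$.
\end{prop}

\begin{proof}
Let $\w\mu\in\cE(\w L,\w s)$, and let $\mathbf C$ be the centralizer of $\w s$, which is connected. We have $X(\w\mu)=\Irr(\beta(\w\mu))\cap\cE(\w G,\w s)$. Since $\ell\geq7$, the Jordan decomposition maps this set onto one unipotent $2$-Harish-Chandra series of $\mathbf C^F$. The Levi subgroup of that series is $\mathbf C\cap\w\bL^*$, its cuspidal character has the degree of the Jordan correspondent of $\w\mu$, and duality identifies its relative Weyl group with $W$; see \cite{CE99,En08}.

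By \cite[Theorem 3.2]{BMM}, $W$ is a reflection group and $\Irr(W)$ parametrizes the series, with multiplicities $\pm\eta(1)$. Both steps can be made equivariant, by \cite[Theorem 7.1]{DM} for linear characters and by \cite[Theorems 3.1 and 3.4]{CS13} for automorphisms.

The congruence of Lemma~\ref{mult} also holds in $\mathbf C^F$. By the degree formula, the Jordan decomposition changes its right-hand side only by a power of $q\equiv-1\pmod\ell$. So the multiplicities agree up to sign modulo $\ell$, and they are small.
\end{proof}

We use Lusztig's theorem \cite{Lus} that restrictions from $\w G$ to $G$, and from $\w L$ to $L$, are multiplicity free.

\begin{lem}\label{stab}
We have $\wh A\cap\w G=G\w L_\mu$.
\end{lem}

\begin{proof}
Let $u$ be the number of constituents of $\w\mu_L$ that are $N$-conjugate to $\mu$. We have to show that $u=1$. Let $R_0\leq R_1$ be the stabilizers of $\w\mu$ and of $\beta(\w\mu)$ in $\Irr(\w G/G)$. By Proposition~\ref{jordan}, $R_1$ is the stabilizer of $\chi_1$, the character labelled by $1_W$. So $(\chi_1)_G$ has $|R_1|$ constituents, while $\w\mu_L$ has $|R_0|$.

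The group $\w L$ permutes both sets transitively. Hence exactly $u|R_1:R_0|$ constituents of $(\chi_1)_G$ lie in $X(\mu)$, and they all have the same multiplicity $m$ in $R\mu$. On the other hand, exactly $|R_1:R_0|$ conjugates of $\w\mu$ under $N_{\w G}$ lie over $\mu$. Therefore
\[mu|R_1:R_0|=[(\chi_1)_G,R\mu]=[\chi_1,R(\mu^{\w L})]=\pm|R_1:R_0|,\]
and $u=1$.
\end{proof}

For a finite group $H$ let $B_0(H)\leq H^2(H,\mathbb C^\times)$ be the group of classes that vanish on all abelian subgroups. A class $\alpha$ lies in $B_0(H)$ if and only if $\mathbb C_\alpha H$ has as many simple modules as $\mathbb CH$; otherwise it has fewer. By Bogomolov \cite{Bog}, $B_0(H)=0$ if every Sylow subgroup of $H$ is abelian-by-cyclic. Also $B_0(H)=0$ if $H$ has a faithful representation with rational field of invariants, and hence if $H$ is a reflection group.

\begin{proof}[\bf Proof of Theorem~\ref{large} for $d=2$]
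Put $J:=G\w L_\mu$ and choose an extension $\wh\mu\in\Irr(L_J)$ of $\mu$. Then $\w\mu:=\wh\mu^{\w L}$ is irreducible. By Lemma~\ref{stab}, induction is a bijection $X(\wh\mu)\to X(\w\mu)$ that preserves multiplicities, and $W\cong(N_J)_{\wh\mu}/L_J$. So Proposition~\ref{jordan} holds with $J$ and $\wh\mu$ in place of $\w G$ and $\w\mu$. Write $X:=X(\wh\mu)$ and $Y:=Y(\wh\mu)$.

{\sf Step 1. An auxiliary group.}
By Lemma~\ref{stab}, $\wh A/J$ embeds in $E$. If it is cyclic, let $A^\natural\leq N_{\wh A}$ be generated by a $\sigma$-fixed element that maps to a generator.

Suppose that it is not cyclic. Since $q$ is an odd power of $r$, we have $G=D_4(q)$, and $\wh A$ induces triality. Then $\w G/J$ is trivial or is the Klein four group of diagonal automorphisms, so $H^1(\wh A/J,\w G/J)=0$. After replacing $\mu$ by an $\w L$-conjugate we have $\wh A=J\rtimes A^\natural$ with $A^\natural\leq E$.

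Let $\mathcal R:=\Irr(J/G)$, and let $C$ be the group of $|\mathcal R|$-th roots of unity. Let $\nu\in\mathcal R$ act on $J\times C$ by $(g,z)\mapsto(g,z\nu(g))$, and put
\[\Gamma:=\big((J\times C)\rtimes\mathcal R\big)\rtimes A^\natural.\]
We identify characters of $J$ with characters of $J\times C$ over the identity character of $C$. Then $\mathcal R$ acts on them by multiplication. The automorphism $\sigma$ acts on $\Gamma$, trivially on $C$, $\mathcal R$ and $A^\natural$. Let $\Gamma_X$ be the stabilizer of $X$, and let $H:=\Gamma_X/(J\times C)$. This is a small group.

The Sylow subgroups of $H$ are abelian-by-cyclic. This is clear if $A^\natural$ is cyclic. In the triality case $H\cap\mathcal R$ is trivial on $\Z(\w G)$ and so is a $2$-group, while $E$ has Sylow $2$-subgroups of order $2$ and abelian Sylow subgroups for odd primes.

Let $\Gamma_1$ be a subgroup of $\Gamma_X$ containing $J\times C$, or a central extension of one that is inflated from $H$ and has small kernel. The $\ell$-blocks of $\Gamma_1$ covering $\beta(\wh\mu)$ have defect group $Q$. Their $\sigma$-invariant characters are those over $X$, and likewise locally. So Lemma~\ref{count} gives
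\begin{equation}\label{star}
|\Irr(\Gamma_1\mid X)|=|\Irr(\NN_{\Gamma_1}(Q)\mid Y)|,
\end{equation}
also when we prescribe the character of the central kernel.

{\sf Step 2. An invariant extension.}
By \eqref{star} we have $|Y|=|X|=|\Irr(W)|$. As $B_0(W)=0$, the character $\wh\mu$ has an extension $\xi$ to $(N_J)_{\wh\mu}$. Thus $Y$ consists of the characters $\chi'_\eta:=(\xi\eta)^{N_J}$ with $\eta\in\Irr(W)$.

Let $h\in H$ have order $m$. The preimage of $\langle h\rangle$ has $\frac1m\sum_{i,j=1}^m|X^{\langle h^i,h^j\rangle}|$ irreducible characters over $X$, and the same formula holds for $Y$. By \eqref{star} and induction on $m$ we get $|X^h|=|Y^h|$.

Put $\wh W:=\NN_\Gamma(Q)_{\wh\mu}/(L_J\times C)$, so that $\wh W/W\cong H$. Write $\xi^h=\xi\epsilon_h$ with $\epsilon_h$ a linear character of $W$. Then $h$ acts on $Y$ by $\eta\mapsto\eta^h\epsilon_h$. Computing the trace of this map on class functions, we see that $|Y^h|$ is the sum of the values of $\epsilon_h$ on the $h$-stable classes of $W$. By Proposition~\ref{jordan}, $|X^h|$ is the number of these classes. So $\epsilon_h$ is $1$ on every $h$-stable class.

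The linear characters of the real reflection group $W$ are the functions from its classes of reflections to $\{\pm1\}$, and $H$ permutes these classes. By Shapiro's lemma the cocycle $h\mapsto\epsilon_h$ is a coboundary. So we may assume that $\xi$ is $H$-invariant. Then $\chi_\eta\mapsto\chi'_\eta$ is $H$-equivariant.

{\sf Step 3. The cocycles.}
Let $\alpha_\eta,\alpha'_\eta\in H^2(H_\eta,\mathbb C^\times)$ be the obstructions to extending $\chi_\eta$ and $\chi'_\eta$. We claim that $\alpha_\eta=\alpha'_\eta$. If $\bG$ has an exceptional isogeny, then $\w G=G$ and $H$ is cyclic, so there is nothing to prove.

Otherwise each element of $N_A$ is induced by an endomorphism that acts on $\Lambda$ as $r^i$ times a map of finite order. Divide this action by $(-r)^i$. Since $F$ acts as $-q$ and $q$ is an odd power of $r$, we obtain an action of $\wh W$ on $\Lambda\otimes\mathbb R$ that normalizes $W$. So $\wh W$ is the semidirect product of $W$ with the stabilizer of a chamber, which acts by automorphisms of the Coxeter graph.

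The automorphism group of a connected finite Coxeter graph has cyclic Sylow subgroups. By the character theory of wreath products, every $\eta\in\Irr(W)$ therefore extends to $\wh W_\eta$. So $\alpha'_\eta$ is the restriction to $H_\eta$ of one class $\alpha\in H^2(H,\mathbb C^\times)$, the obstruction of $\xi$.

Apply \eqref{star} to the central extension defined by $\alpha^{-1}$. With $\eta$ running over representatives of the $H$-orbits, it reads
\[\sum_\eta|\Irr(\mathbb C_{\alpha_\eta/\alpha'_\eta}H_\eta)|=\sum_\eta|\Irr(H_\eta)|.\]
Each term on the left is at most the corresponding term on the right. Hence $\alpha_\eta/\alpha'_\eta\in B_0(H_\eta)=0$.

{\sf Step 4. Descent to $G$.}
By Step 3, $\chi_\eta\otimes\overline{\chi'_\eta}$ extends over the diagonal of its stabilizer in $\NN_\Gamma(Q)$. Induce such an extension to the group formed with the full diagonal $\Delta\NN_\Gamma(Q)$, and sum over the $H$-orbits. We get a module $\w V$ whose restriction to $J\times N_J$ affords $\sum\psi\otimes\overline{\psi'}$. Here $\psi\mapsto\psi'$ is a bijection $\Irr(J\mid X(\mu))\to\Irr(N_J\mid Y(\mu))$, and it maps $X(\mu_J)$ onto $Y(\mu_J)$ for every extension $\mu_J$ of $\mu$.

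The eigenspaces of $\Delta\mathcal R$ grade $\w V$ by $J/G$, compatibly with the gradings of the group algebras of $J$ and $N_J$. So the fixed space $V$ of $\Delta\mathcal R$ induces a Morita equivalence between the identity components \cite[Section 5.1]{Marcus}. Thus $V$ is a module for $(G\times N)\Delta N_J$ whose restriction to $G\times N$ has the required form. It is stable under the diagonal of $\NN_{J\rtimes A^\natural}(Q)$. Hence it extends to $(G\times N)\Delta N_{\wh A}$. This is immediate if $\wh A=J\rtimes A^\natural$. Otherwise it holds because $V$ is multiplicity free and $\wh A/J$ is cyclic.

Part (b) holds for $J$ by construction. Every admissible subgroup of $A_\chi$ lies in $J$, and $\mu_J$ restricts irreducibly to it, so (b) holds in general.

By Lemma~\ref{mult} and Proposition~\ref{jordan} we have $\psi(1)/(|G:N|\psi'(1))\equiv\pm1\pmod\ell$. A graded equivalence preserves this ratio, so it equals $\chi(1)/(|G:N|\chi'(1))$ for $\chi$ under $\psi$. By Lemma~\ref{mult} again, the two sides of (a) agree up to sign modulo $\ell$. They are small, so (a) follows.
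\end{proof}

\section{Maps between height zero characters}\label{sec5}

Let $b$ be a $\sigma$-stable block as in Proposition~\ref{structure}. By coprime action we may choose $\bL$, $f$ and $(D,e)$ to be $\sigma$-stable. Then $\sigma$ centralizes $D$ and the element $\delta$ of Lemma~\ref{char}. We have $N=\NN_G(T)$. Let $c$ be the unique block of $N$ covering $f$. It has defect group $D$, and $c^G=b$.

\begin{theorem}\label{three}
There is an $\NN_A(T)_b$-equivariant bijection $\Irr_0(b)\to\Irr_0(c)$ under which corresponding characters admit block isomorphisms.
\end{theorem}

\begin{proof}
Every $\mu\in\Irr(f)$ is the product of $\lambda$ with a function that depends only on the $3$-part of an element. Lusztig restriction commutes with multiplication by such functions \cite[Theorem 21.4]{CE04}, so $\mu$ is $d$-cuspidal. It is $\sigma$-invariant because $f$ is $\sigma$-stable.

By Proposition~\ref{structure}(c), the group $\NN_A(T)_b$ permutes the sets $X(\mu)$ with $\mu\in\Irr(f)$. Apply Theorem~\ref{large} to representatives of the orbits and transport the result. We obtain an equivariant bijection
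\[\bigcup_{\mu\in\Irr(f)}X(\mu)\longrightarrow\bigcup_{\mu\in\Irr(f)}Y(\mu)=\Irr(c),\qquad\chi\longmapsto\chi',\]
with matchings.

{\sf Heights.} We use Lemma~\ref{cong} for the prime $3$ and the pair $(T,f)$. It shows that $3\nmid S(\chi)$ if and only if $\chi\in\Irr_0(b)$. In particular $\Irr_0(b)$ lies in the domain of our bijection. For $\chi\in X(\mu)$, Theorem~\ref{large}(a) gives
\[S(\chi)=|N_f:N_\mu|\,[\chi,R\mu]=\pm|N_f:N_\mu|\,[\chi'_L,\mu]=\pm\frac{\chi'(1)}{|N:N_f|\,\lambda(1)}.\]
The valuation of the last term is the height of $\chi'$. So $\Irr_0(b)$ is mapped onto $\Irr_0(c)$.

{\sf Blocks.} Let $\chi\in\Irr_0(b)$, and let $\kappa\colon K/G\to k^\times$ be as in Lemma~\ref{correct}. Let $x\in K\cap\w G$ be a $3'$-element, put $J:=\langle G,\Z(\w G),x\rangle$, and let $\psi\in\Irr(J)$ extend $\chi$. Then $\psi$ has height zero, and $\bl(\psi)$ has defect group $D\Z(\w G)_3$.

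Put $T_J:=T\Z(\w G)_3$. There is a block $f_J$ of $L_J$ that covers $f$ and has defect group $T_J$, such that $(T_J,f_J)$ is normal in a maximal $\bl(\psi)$-Brauer pair. By Lemma~\ref{cong}(b) some $\mu_J\in\Irr(f_J)$ satisfies $[\psi,R\mu_J]\neq0$. So $\psi\in X(\mu_J)$ by Lemma~\ref{mult}, and $\psi'$ lies over $\mu_J$ by Theorem~\ref{large}(b). Therefore $\bl(\psi')^J=f_J^J=\bl(\psi)$, and $\kappa(x)=1$.

As $\kappa$ has order prime to $3$, it is trivial on $K\cap\w G$. So it is a character of a subgroup of $A/\w G\cong E$. Since $[E,E]$ is a $3$-group, $\kappa$ extends to $E$. Lemma~\ref{correct} completes the proof.
\end{proof}

The case left open by Lemma~\ref{char} requires one more local comparison.

\begin{lem}\label{extra}
If $T$ is not characteristic in $D$ and $b$ is not the principal block of $G_2(q)$, then $b_0$ satisfies the inductive AM condition.
\end{lem}

\begin{proof}
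By Lemma~\ref{descent}, the conclusion of Theorem~\ref{three} holds for $b_0$. The groups $T$, $D$ and the element $\delta$ lie in $A_0$, and the Brauer categories agree. So we work in $A_0$ and omit the index $0$. Put
\[H_2:=\NN_A(D,e),\quad H_1:=H_2\cap\NN_A(T),\quad M_i:=H_i\cap G.\]
Let $e_i$ be the block of $M_i$ covering $e$. By the Frattini argument $A_b=GH_1$. Since $\delta$ centralizes $\Cent_G(T)$, it lies in $H_1$.

Induction from the stabilizer of a block changes neither the factor sets nor the scalars of Notation~\ref{not_iso}; see \cite[Theorem 3.14]{NS}. So we may replace $\NN_G(T)$ by $\NN_G(T,f)$, and $\NN_G(D)$ by $M_2$.

Characters of height zero are trivial on $Z:=\Z(D)=[D,D]\leq\Z(G)$. The group $\NN_G(T,f)/\Cent_G(T)$ acts on $T\cong C_3^2$ and centralizes $Z$, so it embeds in $\mathfrak S_3$. Hence $D\Cent_G(T)$ is normal in $\NN_A(T,f)$. Modulo $Z$ it is a $3$-extension of $\Cent_G(T)/Z$ in which the defect group $T/Z$ of $f$ is central. The Dade--Glauberman--Nagao correspondence, in the form of \cite[Theorem 5.13, Corollary 5.14 and Section 4]{NS}, now gives an $H_1$-equivariant bijection with block isomorphisms from the height zero characters of $\NN_G(T,f)$ over $f$ onto $\Irr_0(e_1)$.

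It remains to compare $\Irr_0(e_1)$ with $\Irr_0(e_2)$, preserving factor sets and scalars. Write $\Aut(D)=\overline D\rtimes\GL_2(3)$ with $\overline D:=D/Z$. The inertial quotient $I:=M_2/D\Cent_G(D)$ is a $3'$-subgroup of $\SL_2(3)$. It is normalized by the image of $\delta$, which has order $3$. So either $I\leq\{\pm1\}$, in which case $M_1=M_2$ and we are done, or $I\cong Q_8$.

In the latter case the canonical character $\zeta$ of $e$ has four extensions to $M_2/D$, as $Q_8$ has trivial multiplier. Let $U$ be the preimage in $H_2\cap\w G$ of the Sylow $3$-subgroup of $\w G/G$. It is normal in $H_2$ and acts on the four extensions through a $3$-group. The action is non-trivial, because $\delta$ permutes the non-trivial linear characters of $Q_8$. So $U$ fixes exactly one extension $\wh\zeta$, which is therefore $H_2$-invariant. By Gallagher's theorem
\[\Irr_0(e_2)=\wh\zeta\cdot\Irr(\overline D\rtimes Q_8),\qquad\Irr_0(e_1)=\wh\zeta_{M_1}\cdot\Irr(\overline D\rtimes\{\pm1\}).\]

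Let $B\leq\GL_2(3)$ be the stabilizer of $T/Z$. Inclusion induces $B/\{\pm1\}\cong\GL_2(3)/Q_8\cong\mathfrak S_3$. As an $\mathfrak S_3$-set, each of $\Irr(\overline D\rtimes Q_8)$ and $\Irr(\overline D\rtimes\{\pm1\})$ consists of three fixed points and one orbit of length three. Choose an equivariant bijection $\eta_2\mapsto\eta_1$. As $\mathfrak S_3$ has cyclic Sylow subgroups, $\eta_2$ and $\eta_1$ extend to their stabilizers in $\overline D\rtimes\GL_2(3)$ and $\overline D\rtimes B$.

Tensor these extensions with one projective representation of $H_2$ associated with $\wh\zeta$. The two resulting projective representations have the same factor set. On $\Cent_A(D)\cap H_2$ both are multiples of the representation associated with $\wh\zeta$, so they have the same scalars. Combining the three comparisons gives the inductive AM condition with $Q=D$.
\end{proof}

\begin{proof}[\bf Proof of Theorem~\ref{thmC}]
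The condition holds for alternating groups by \cite{Sp13}. It holds for sporadic groups, the Tits group and the groups of Lie type with exceptional multiplier by \cite{Breuer}, and for the Ree groups ${}^2F_4(2^{2m+1})$ by \cite{Ma14}. The Suzuki groups have order prime to $3$.

Next let $G$ be the universal cover of a simple group of Lie type in characteristic $3$, or let $G=G_2(q)$ with $3\nmid q$. Let $P$ be a Sylow $3$-subgroup. In both cases $\Cent_G(P)=\Z(P)\Z(G)$. So the blocks of maximal defect of $G$ and of $\NN_G(P)$ are determined by the characters of $\Z(G)_{3'}$. The inductive McKay condition \cite{CS25}, with \cite[Theorem B]{Rossi}, gives an equivariant bijection $\Irr_{3'}(G)\to\Irr_{3'}(\NN_G(P))$ with matchings, and hence it respects these blocks.

In characteristic $3$, the automorphisms that centralize $P$ have $3$-power order \cite[Corollary 3.1.4]{GLS}. So $\kappa=1$ in Lemma~\ref{correct}. All other blocks have central defect, so the condition holds for these groups. For $G_2(q)$ the outer automorphism group is cyclic, so $\kappa$ extends. Thus the condition holds for the principal block of $G_2(q)$.

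There remain the groups $G_0$ of Notation~\ref{not_field}. Ruhstorfer \cite{Ru22a} has shown that the condition for all their blocks follows from the condition for the strictly quasi-isolated ones. His hypothesis on stabilizers and extensions of characters is now a theorem, completed in \cite{Sp25}.

So let $b_0$ be a strictly quasi-isolated block of $G_0$ with non-central defect groups, other than the principal block of $G_2(q_0)$. It is the correspondent of a $\sigma$-stable block $b$ of $G$. By Lemma~\ref{series}, Proposition~\ref{structure} applies to $b$. If $T$ is characteristic in $D$, then Theorem~\ref{three} and Lemma~\ref{descent} give the inductive AM condition for $b_0$ with $Q=T$. Otherwise Lemma~\ref{extra} gives it.
\end{proof}

\begin{proof}[\bf Proof of Theorems~\ref{thmA} and~\ref{thmB}]
Given Theorem~\ref{thmC}, these are \cite[Theorem C]{Sp13} and \cite[Theorem 7.1]{NS}, respectively.
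\end{proof}

\end{document}
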